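\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\Sc}{Sc}
\newcommand\R{\mathbb R}
\newcommand\Z{\mathbb Z}
\newcommand\E{\mathbb E}
\newcommand\e{\mathrm e}
\newcommand\ii{\mathrm i}
\newcommand\eps{\varepsilon}
\newcommand\hh{\mathfrak h}
\newcommand\cc{\mathsf c}
\newcommand\cL{\mathcal L}
\newcommand\cK{\mathcal K}
\newcommand\cP{\mathcal P}
\newcommand\cD{\mathcal D}
\newcommand\cE{\mathcal E}
\newcommand\cR{\mathcal R}
\newcommand\cN{\mathcal N}
\newcommand\bG{\mathbf G}
\newcommand\bp{\mathbf p}
\newcommand\bq{\mathbf q}
\newcommand\scal[1]{\langle #1\rangle}
\newcommand\en[1]{\|#1\|_{\mathrm{en}}}
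\def\le{\leqslant}
\def\ge{\geqslant}

\begin{document}

\title[Slowly decaying random potentials]
{Absolutely continuous spectrum of Schr\"odinger operators with slowly decaying random potentials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study an Anderson-type Schr\"odinger operator on $\R^d$, $d\ge2$, whose potential is multiplied by $\scal{x}^{-\alpha}$ with $0<\alpha<\frac13$. The single-site distribution is bounded and non-degenerate but otherwise arbitrary, and there is no condition on the size or the sign of the coupling. We prove that, almost surely, the absolutely continuous spectrum is $[0,\infty[$, the singular continuous spectrum is empty, and positive eigenvalues do not accumulate outside an explicit discrete set. For attractive potentials, the localized states found by Figotin, Germinet, Klein and M\"uller therefore coexist with extended states however slowly the envelope decays as a power. Repulsive potentials have no localized phase, which settles a problem stated by these authors.
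\end{abstract}

\maketitle

\section{Introduction and results}

If a random potential is multiplied by an envelope of size $|x|^{-\alpha}$, a wave at distance $R$ from the origin has a mean free path of order $R^{2\alpha}$. For $\alpha>\frac12$ it leaves after finitely many collisions. In this regime absolutely continuous spectrum was established, for centered random variables, by Bourgain on $\Z^2$ \cite{Bo1} and by Denisov on $\R^3$ \cite{De}. For $\alpha<\frac12$ the wave is scattered infinitely often and can only escape by diffusion. In one dimension it does not escape, and the spectrum is pure point \cite{KU,KLS}. In higher dimensions we know of no published result on the spectral type; the construction in \cite{Bo2}, for $d\ge5$ and $\alpha>\frac13$, yields an extended state at the spectral edge only. Without randomness, even Simon's $\mathrm L^2$ condition does not guarantee continuous spectrum \cite{BY}.

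Figotin, Germinet, Klein and M\"uller \cite{FGKM} considered the continuum model with small $\alpha$ as an approximation to the ergodic one. For attractive potentials they proved localization at the bottom of the spectrum, uniformly in $\alpha$. They asked whether continuous spectrum coexists with it. For repulsive potentials they stated the existence of a localized phase at low energies and small $\alpha$ as an open problem. Since then, diffusion has been derived on long finite time scales \cite{ESY,BDH}. Very recently, an interval of absolutely continuous spectrum was obtained for the weakly disordered ergodic model with uniform distribution on $\Z^d$, $d\ge3$ \cite{OA1}; see \cite{YaYi} for further lattice results.

In this paper we answer both questions of \cite{FGKM} in every dimension $d\ge2$. Let
\begin{equation}\label{defH}
 H_\omega:=-\Delta+\scal{x}^{-\alpha}\sum_{j\in\Z^d}\omega_j\,u(x-j)
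 \quad\text{on }\mathrm L^2(\R^d),\qquad \scal x:=\sqrt{1+|x|^2}.
\end{equation}
The function $u\ge0$ is bounded, compactly supported, and not almost everywhere zero. The real random variables $\omega_j$ are independent, identically distributed and bounded, with mean $\bar\omega$ and variance $\sigma^2>0$. The coupling constant and its sign are included in the $\omega_j$. We assume
\begin{equation}\label{range}
 0<\alpha<\tfrac13,\qquad\text{or}\qquad 0<\alpha<\tfrac12\ \text{ and }\ \bar\omega=0 .
\end{equation}

Call $E>0$ a \emph{threshold}, $E\in\mathcal T$, if for some $p\in\R^d$ the origin lies in the convex hull of $\{p+n: n\in2\pi\Z^d,\ |p+n|^2=E\}$. We may then take $|p|^2=E$. The vector $p$ lies in the span of the vectors $n$ involved, and it is determined by the equations $2p\cdot n=-|n|^2$. Since $|n|\le2\sqrt E$, the set $\mathcal T$ is a locally finite subset of $[\pi^2,\infty[$.

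\begin{theorem}\label{main}
Let $d\ge2$, and let $H_\omega$ be as in \eqref{defH}--\eqref{range}. The following holds almost surely.
\begin{enumerate}
\item The absolutely continuous spectrum of $H_\omega$ is $[0,\infty[$, and it has infinite multiplicity.
\item $H_\omega$ has no singular continuous spectrum. Every compact subset of $]0,\infty[\,\setminus\mathcal T$ contains at most finitely many eigenvalues, counted with multiplicity.
\item For every bounded function $\chi$ of compact support, $\chi(H_\omega-z)^{-1}\chi$ extends norm-continuously from $\im z>0$ to all points of $]0,\infty[\,\setminus\mathcal T$ that are not eigenvalues.
\end{enumerate}
\end{theorem}

\begin{remark}
If $\omega_0\le0$ has a bounded density, the uniform Anderson and dynamical localization of \cite[Thm.~1]{FGKM} thus coexists with absolutely continuous spectrum for every $\alpha\in\,]0,\frac13[$. If $\omega_0\ge0$, there is no interval in the spectrum on which it is pure point, and no interval in which the eigenvalues are dense.
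\end{remark}

\begin{remark}
Bernoulli distributions are allowed. So is $d=2$, where the ergodic model is expected to be localized at all energies; see \cite{OA2} for the lattice.
\end{remark}

\begin{remark}
We do not exclude isolated embedded eigenvalues, and we prove nothing outside the range \eqref{range}. The condition $\alpha<\frac13$ is used only in \eqref{freeze}, to freeze the mean potential over one mean free path.
\end{remark}

We start from a non-random dissipative operator and uncover the potential in small pieces, each time removing a matching amount of damping. This scheme is the one of \cite{OA1}, and so are the three quantities that we monitor: the fourth-power row sums of the resolvent, its entrywise square, and a Laplacian supplied by the Ward identity. It has roots in the resolvent flows of \cite{vSW,YY} and in \cite{BDH}. The control of successive Schur complements by a matrix martingale is due to Kyng and Sachdeva \cite{KS}. We use no result of these papers. Apart from textbook material we need only an inequality of Tropp \cite{Tr}.

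Several points are specific to our problem. A continuum scatterer has infinitely many channels, so the Laplacian becomes a non-symmetric form on operator-valued functions, whose coercivity has to be proved. The mean potential is much larger than the damping and causes Bragg reflection. Finally, spectral averaging is not available for singular distributions. We replace it by estimates that hold for all energies at once, and by a decay theorem for non-radiating solutions in the spirit of Agmon \cite{Ag}.

Section~\ref{secuncover} sets up the procedure. Sections~\ref{secinitial} and~\ref{secforms} treat its initial state, and Section~\ref{secflow} shows that the initial bounds persist. Theorem~\ref{main} is deduced in Section~\ref{secspec}.

\section{Uncovering the potential}\label{secuncover}

We shall derive Theorem~\ref{main} from a result for an envelope that is flattened near the origin. Fix a compact interval $I\subset\,]0,\infty[\,\setminus\mathcal T$, let $E\in I$, and let $a$ be large. Constants $c,C>0$ depend only on $d,u,\alpha,I$ and the law of $\omega_0$. The symbol $o(1)$ refers to $a\to\infty$ and is uniform in all other variables. Schatten norms are denoted by $\|\cdot\|_p$. For $j\in\Z^d$, $\chi_j$ is the indicator function of a ball of fixed radius about $j$ that contains the unit cube at $j$ and the support of $u(\cdot-j)$.

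Put $|x|_a:=\max\{\scal x,a\}$, $\gamma(x):=|x|_a^{-\alpha}$ and $\hh:=\mathrm L^2(\{u>0\})$. Define $B_j:\mathrm L^2(\R^d)\to\hh$ by
\[
 (B_j\psi)(x):=\bigl(u(x)\gamma(x+j)/\gamma(j)\bigr)^{1/2}\psi(x+j),
\]
and define $B_j^\circ$ in the same way with $\gamma=1$. Then $\|B_j-B_j^\circ\|\le C/|j|_a$. The operator
\[
 H^a:=-\Delta+\sum_j\gamma(j)\omega_jB_j^*B_j
\]
differs from $H_\omega$ by a bounded potential supported in $|x|\le a$.

The operator $g(z):=u^{1/2}(-\Delta-z)^{-1}u^{1/2}$ on $\hh$ continues analytically from $\im z>0$ across $I$. We write $g:=g(E)$. Its imaginary part is a real, non-negative trace class operator of infinite rank:
\[
 \rho:=\im g=\int_{\mathbb S^{d-1}}P_\theta\,d\theta,\qquad
 P_\theta:=e_\theta e_\theta^*,\qquad e_\theta(x):=c_E\,u(x)^{1/2}\e^{\ii\sqrt E\,\theta\cdot x},
\]
with $c_E>0$. The function $\Gamma(\theta):=\scal{e_\theta,\rho e_\theta}$ is even and bounded below.

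\begin{theorem}\label{lap}
With probability $1-o(1)$, all operators $\chi_i(H^a-z)^{-1}\chi_j$ extend norm-continuously from $\im z>0$ to the interior of $I$, and there $B_j(H^a-E-\ii0)^{-1}B_j^*\to g(E)$ as $|j|\to\infty$.
\end{theorem}

The proof is completed in Section~\ref{secflow}. We first split the random variables.

\begin{lemma}\label{layers}
On a larger probability space, $\omega_0=\bar\omega+\sum_{n\ge1}\omega_{0,n}$, where the $\omega_{0,n}$ are uniformly bounded martingale differences with conditional variance exactly $2^{-n}\sigma^2$.
\end{lemma}

\begin{proof}
Let $\mu$ be a compactly supported law with mean $m$ and variance $v>0$. The law $\mu_x:=(1-p)\delta_x+p\mu$ has variance $pv+p(1-p)(x-m)^2$. This equals $v/2$ for a unique $p=p(x)\in\,]0,\frac12]$. If $x$ is drawn with law proportional to $\mu(dx)/(1-p(x))$, then $\E\mu_x=\mu$. Iteration gives a martingale of laws with variances $2^{-n}\sigma^2$. Their means form a bounded martingale, and its limit has the original law.
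\end{proof}

We do this independently at all sites. A \emph{port} is a pair $\nu=(j,n)$; where a position is required, $\nu$ stands for $j$. It carries the variable $\xi_\nu:=\gamma(j)\omega_{j,n}$ and the \emph{weight} $s_\nu:=2^{-n}\sigma^2\gamma(j)^2$. It is \emph{heavy} if $n\le\log^2|j|_a$, and \emph{light} otherwise.

Initially all ports are \emph{open}. They are \emph{closed} one at a time, in steps $k=0,1,\dots$, and the steps are grouped into rounds. Round $t$ closes the ports with $n+\lfloor\log^3|j|_a\rfloor=t$: first the light ones, then the heavy ones in an independent, uniformly random order. The \emph{scale} of round $t$ is
\[
 b=b_t:=\exp(t^{1/3})>a .
\]
Unless stated otherwise, $b$ is the scale of the step under discussion. A quantity is \emph{negligible} if it is at most $C\exp(-c\log^2b)$. The following facts are immediate from the definitions.

\begin{itemize}
\item The ports of the current round have $|\nu|_a<b$. All heavy open ports have $|\nu|_a\ge b/2$. The light open ports have negligible total weight.
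\item At most $\log^3b$ rounds have taken place. For $\beta>0$ we have $\sum_{b_t\ge r}b_t^{-\beta}\le C_\beta r^{-\beta}\log^2r$.
\item At a heavy step $k$, the port to be closed is uniformly distributed in the set $\cR_k$ of open ports of the round. With $n_k:=|\cR_k|$, the sum of $1/n_k$ over the heavy steps of a round is at most $C\log b$.
\item The total weight $S_j$ of the open ports at $j$ is comparable to $S(j)$, where $S(x):=\gamma(x)^22^{-(t-\log^3|x|_a)_+}$. Moreover $S\le Cb^{-2\alpha}$ and $|\nabla\log S|=o(1)$.
\end{itemize}
Since $\E|\xi_\nu|\le s_\nu^{1/2}$, Markov's inequality shows that, with probability $1-o(1)$,
\begin{equation}\label{light}
 \text{in every round, $\textstyle\sum|\xi_\nu|$ over its light ports is negligible.}
\end{equation}

The state before step $k$ is described by the dissipative operator
\[
 H_k(z):=-\Delta+\sum_j\gamma(j)\bar\omega B_j^*B_j+\sum_{\nu\text{ closed}}\xi_\nu B_\nu^*B_\nu-\sum_jS_jB_j^*g(z)B_j
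\]
and by $G=G_k:=(H_k(z)-z)^{-1}$. We write $\E_k$ for the expectation conditioned on the history before step $k$. Note that $G$ equals its transpose, so that bounds on $G$ also hold for $G^*$. At $z=E$ we set $G_{ij}:=B_iGB_j^*$ and
\[
 \cc_{ij}:=\|\rho^{1/2}G_{ij}\rho^{1/2}\|_2^2,\qquad
 T_{ij}:=\e^{-m|i-j|}+\sum_{i',j'}\e^{-m|i-i'|-m|j-j'|}\cc_{i'j'},
\]
where $m>0$ is a small constant fixed in the next proof. Both kernels are symmetric. Let $d_S$ be the distance with length element $S(x)|dx|$, and let $\Upsilon_S:=\sum_jS_jB_j^*\rho B_j$.

\begin{lemma}\label{apriori}
In every state, $G\chi_j$ extends norm-continuously to $z\in I$. There,
\begin{gather}
 \im G=G\Upsilon_SG^*=G^*\Upsilon_SG\qquad\text{(Ward identity)},\label{ward}\\
 \|S^{1/2}GS^{1/2}\|\le C,\qquad
 \|S^{1/2}\e^{c\,d_S(\cdot,j)}G\chi_j\|^2\le C(1+\|\chi_jG\chi_j\|)\le C/S_j,\label{ct}\\
 \|\chi_iG\chi_j\|^2+\|\chi_i(\im G)\chi_j\|_2^2\le CT_{ij}.\label{major}
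\end{gather}
\end{lemma}

\begin{proof}
Let $\Upsilon:=\sum_jB_j^*\rho B_j$, and let $\Upsilon^\circ$ be its periodic version, formed with the $B_j^\circ$. We claim that $-\Delta-E-\ii\Upsilon^\circ$ is invertible. Its Floquet fibers have compact resolvent and depend continuously on the quasi-momentum and on $E$, so it suffices to show that they are injective. A null vector $\psi$ satisfies $\rho B_0^\circ\psi=0$, and hence $(-\Delta-E)\psi=0$. Thus $B_0^\circ\psi$ is a finite combination of the $e_\theta$ and is orthogonal to all of them. So $\psi$ vanishes where $u>0$, and $\psi=0$ by analyticity.

Let $z=E+\ii y$ with $y>0$ small. By the claim and the Combes--Thomas argument, $K:=(H_k(z)-z-\ii\Upsilon)^{-1}$ is bounded from $\mathrm H^{-1}$ to $\mathrm H^1$ and decays like $\e^{-4m|i-j|}$ for some $m>0$. We have
\begin{equation}\label{GK}
 G=K-\ii K\Upsilon G=K-\ii K\Upsilon K-K\Upsilon G\Upsilon K .
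\end{equation}
Since $\|g(z)-g\|\le Cy$ and $S=o(1)$, we also have $\im G\ge G^*\Upsilon_SG$. Therefore the block matrix $M:=(\sqrt{S_iS_j}\,\rho^{1/2}G_{ij}\rho^{1/2})$ satisfies $\im M\ge M^*M$, which gives $\|M\|\le1$. Now \eqref{GK} and the slow variation of $S$ yield
\[
 \|S^{1/2}GS^{1/2}\|_{\mathrm H^{-1}\to\mathrm H^1}\le C,\qquad
 \|S^{1/2}G\chi_j\|^2_{\mathrm L^2\to\mathrm H^1}\le C(1+\|\chi_jG\chi_j\|).
\]
The second bound implies $\|\chi_jG\chi_j\|\le C/S_j$. If $\phi$ is bounded and $|\nabla\phi|\le cS$, conjugation by $\e^\phi$ changes $H_k$ by a form bounded by $Cc\|S^{1/2}\psi'\|_{\mathrm H^1}\|S^{1/2}\psi\|_{\mathrm H^1}$. For small $c$, a Neumann series with truncations of $\phi=c\,d_S(\cdot,j)$ gives \eqref{ct}, uniformly in $y$.

Because $d_S(x,j)$ grows like $|x|^{1-2\alpha}$, these bounds and the resolvent identity show that $G\chi_j$ is Lipschitz in $z$. We may thus let $y\downarrow0$, which also gives \eqref{ward}. Finally, \eqref{major} follows from \eqref{GK}, from $\im K=K(\Upsilon_S+\Upsilon)K^*$, and from $\tr\rho<\infty$.
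\end{proof}

We record three consequences. For $|i|_a,|j|_a\le2b$, the norm of $\chi_iG\chi_j$ and its Lipschitz constant in $E$ are at most $\exp(C\log^3b)$. Next, the untouched exterior region screens what happens inside:
\begin{equation}\label{screen}
 T_{ij}\le\exp(-c|i|_a^{1-2\alpha})\qquad\text{if }|j|_a\le b,\ |i|_a\ge2b .
\end{equation}
Lastly, whenever $\sup_j\|\chi_jG\chi_j\|\le C$,
\begin{equation}\label{rows}
 \sum_iS_i\e^{c\,d_S(i,j)}T_{ij}\le C,\qquad \tr\im G_{jj}\le C .
\end{equation}

\section{The averaged medium}\label{secinitial}

In this section $k=0$, so that $G$ is non-random and $S_j=1/\ell(j)$, where $\ell(x):=\sigma^{-2}|x|_a^{2\alpha}$ is the mean free path. We show that $G$ is close to a damped spherical wave. Let $\theta(x):=x/|x|$.

\begin{lemma}\label{initial}
There is $\kappa_0>0$ such that
\begin{equation}\label{local0}
 \|G_{jj}-g\|\le C|j|_a^{-\kappa_0},\qquad
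 \|\chi_iG\chi_j\|\le C\scal{i-j}^{-1/2}+C|j|_a^{-\kappa_0}.
\end{equation}
Moreover, let $j_0\in\Z^d$, $\ell:=\ell(j_0)$ and $L:=\ell\log^2\ell$. There is a function $\zeta$ on $\Z^d$, with $\zeta(0)=0$, such that
\begin{gather}
 c\,\e^{-C|x|/\ell}\le|x|^{(d-1)/2}|\zeta(x)|\le C\e^{-c|x|/\ell}\qquad(x\ne0),\label{zeta}\\
 \sum_iS_i\bigl\|\bigl(G_{ij}-\zeta(i-j)P_{\theta(i-j)}\bigr)\varphi\bigr\|^2\le C|j_0|_a^{-2\kappa_0}\|\varphi\|^2
 \qquad(|j-j_0|\le L,\ \varphi\in\hh),\label{far}\\
 \sup_{q\in\R^d}\Bigl\|\frac1\ell\sum_x\e^{\ii q\cdot x}\zeta(x)\zeta(-x)\,P_{\theta(x)}\otimes P_{\theta(x)}\Bigr\|\le C|j_0|_a^{-\kappa_0}.\label{osc}
\end{gather}
\end{lemma}

\begin{proof}
Put $\gamma_0:=\gamma(j_0)$, which is comparable to $\ell^{-1/2}$. Put $\vartheta:=\ell^{-\eps_0}$, with $\eps_0>0$ small in terms of $d$. Consider the periodic operator
\[
 H^\circ:=-\Delta+\gamma_0\bar\omega\sum_ju(\cdot-j)-\frac1\ell\sum_jB_j^{\circ*}gB_j^\circ,\qquad G^\circ:=(H^\circ-E)^{-1}.
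\]
Lemma~\ref{apriori} applies to it with $S=1/\ell$. In particular $\|G^\circ\|\le C\ell$.

\emph{Step 1: a Fourier multiplier.} Let $E':=E-\gamma_0\bar\omega\int u$, $u_p:=u^{1/2}\e^{\ii p\cdot x}$ and $\hat u(n):=\int u\,\e^{-\ii n\cdot x}$. Choose a real $h\in C_c^\infty(]-1,1[)$ that equals $1$ near $0$, and set
\[
 \Sigma(p):=-\scal{u_p,gu_p}-\frac{\bar\omega^2}{\sigma^2}\sum_{n\in2\pi\Z^d\setminus0}|\hat u(n)|^2\,\frac{1-h\bigl((|p+n|^2-E)/\vartheta\bigr)}{|p+n|^2-E}.
\]
On a fixed thin shell around the sphere $|p|^2=E$ we have $-C\le\im\Sigma\le-c$ and $|\partial^\beta\Sigma|\le C_\beta\vartheta^{-1-|\beta|}$. Let $\Pi$ be a smooth cutoff supported in this shell and equal to $1$ near the sphere. Define
\[
 Q(p):=\frac{\Pi(p)}{|p|^2-E'+\Sigma(p)/\ell},\qquad R(p):=\frac{1-\Pi(p)}{|p|^2-E}.
\]
The operator $R$ is bounded, and $\|\chi_iR\chi_j\|$ decays rapidly.

We compare $G^\circ$ with $Q+R$ in each Floquet fiber, which is spanned by the plane waves with momenta in a class $[p]=p+2\pi\Z^d$. Call a momentum $p$ resonant if $||p|^2-E|\le\vartheta$. Suppose that $p$ is the only resonant momentum in its class. On the orthogonal complement of this plane wave, the inverse of the compression of $H^\circ-E$ equals the free one up to $O(\gamma_0\vartheta^{-2})$. The Schur complement is $|p|^2-E'+\Sigma(p)/\ell+O(\gamma_0^3\vartheta^{-2})$, and its main term has modulus at least $c\gamma_0^2$. Hence
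\begin{equation}\label{fiber}
 \|(G^\circ-Q-R)[p]\|\le C\gamma_0\vartheta^{-2}(1+\|Q[p]\|).
\end{equation}
This also holds for classes without resonant momenta.

Call the remaining classes bad. Since $E\notin\mathcal T$, distinct spheres $|p+n|^2=E$ meet transversally. So the bad classes are covered by $C\vartheta^{2-d}$ balls of radius $C\vartheta$. In every ball of radius $r\le1$,
\begin{equation}\label{distr}
 \bigl|\{p:\ \|G^\circ[p]\|+\|Q[p]\|\ge1/y\}\bigr|\le Cr^{d-1}y .
\end{equation}
For $Q$ this holds because the radial derivative of $|p|^2+\re\Sigma/\ell$ is at least $c$. For $G^\circ$, let $H'$ be $H^\circ$ without its last term. It is self-adjoint, and $\|G^\circ[p]\|\le C/(\ell^{-1}+\dist(E,\sigma(H'[p])))$. Given $p_*$, the condition $E\notin\mathcal T$ provides a direction $v$ with $v\cdot(p_*+n)>0$ whenever $|p_*+n|^2=E$. For $p$ near $p_*$, the boundedly many eigenvalues of $H'[p]$ near $E$ have eigenvectors close to the span of these plane waves. By the Feynman--Hellmann formula, they increase in the direction $v$ with speed at least $c$. Compactness gives \eqref{distr}.

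Both norms in \eqref{distr} are at most $C\ell$. Integrating \eqref{fiber} and \eqref{distr} over the Brillouin zone, we find
\[
 \int\|(G^\circ-Q-R)[p]\|\,dp\le C\vartheta\log\ell,\qquad\int\|(G^\circ-Q-R)[p]\|^2dp\le C\vartheta\ell .
\]
The Floquet transform of $\chi_j\psi$ is bounded by $C\|\psi\|$ uniformly in $p$. Therefore
\begin{equation}\label{GQ}
 \|\chi_i(G^\circ-Q-R)\chi_j\|\le C\vartheta\log\ell,\qquad \|(G^\circ-Q-R)\chi_j\|^2\le C\vartheta\ell .
\end{equation}

\emph{Step 2: the kernel of $Q$.} It is given by
\[
 \check Q(x)=\ii(2\pi)^{-d}\int_0^\infty dt\int dp\;\e^{\ii p\cdot x-\ii t(|p|^2-E')}\,\Pi(p)\e^{-\ii t\Sigma(p)/\ell}.
\]
Since $\im\Sigma\le-c$, each application of $\partial_p$ or $t\partial_t$ to the amplitude costs at most $C\vartheta^{-2}$, uniformly in $t$. Substitute $t=|x|t'$. Small and large $t'$ are removed by integration by parts in $p$. The only critical point is $p=\sqrt{E'}\theta(x)$, $t'=1/(2\sqrt{E'})$, and it is non-degenerate. For $|x|\ge1$, stationary phase gives $\check Q(x)=c_E^2\zeta(x)+O(\vartheta^{-C}|x|^{-(d+1)/2})$, where
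\[
 \zeta(x):=c_0|x|^{(1-d)/2}\exp\Bigl(\ii\sqrt{E'}|x|-\frac{\ii|x|\,\Sigma(\sqrt{E'}\theta(x))}{2\sqrt{E'}\,\ell}\Bigr),\qquad c\le|c_0|\le C .
\]
This function satisfies \eqref{zeta}. Expanding it on the support of $u$, we get
\[
 \bigl\|B_i^\circ QB_j^{\circ*}-\zeta(i-j)P_{\theta(i-j)}\bigr\|\le C\vartheta^{-C}\bigl(\scal{i-j}^{-(d+1)/2}+\gamma_0|\zeta(i-j)|\bigr)
\]
for $|i-j|\ge C$. For $|x|\le\ell^{1/16}$, the times $t\ge\ell^{1/8}$ are non-stationary, while at earlier times the integrand differs from the free one by $O(t\gamma_0)$. For such $x$, then, $\check Q(x)$ is within $C\ell^{-1/4}$ of the kernel of $\Pi/(|p|^2-E-\ii0)$. In particular $|\check Q(x)|\le C\scal x^{-1/2}$ for all $x$. Together with \eqref{GQ}, this proves \eqref{local0} and \eqref{far} for $G^\circ$, with $B^\circ$, $1/\ell$ and $|j_0|_a$ in place of $B$, $S_i$ and $|j|_a$.

In \eqref{osc}, the points with $|x|\le\vartheta\ell$ contribute $O(\vartheta)$. So do the points with $\dist(2\sqrt{E'}\theta(x)+q,2\pi\Z^d)\le\vartheta$, whose directions lie in boundedly many caps of radius $C\vartheta$. Cover the other points by disjoint cubes of side about $\vartheta^{-2}$. On each cube, the phase $2\sqrt{E'}|x|+q\cdot x$ is affine and the remaining factor is constant, up to a relative error $C\vartheta^{-5}/\ell$. Summing the geometric series gains a factor $C\vartheta$. This proves \eqref{osc}.

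\emph{Step 3: the envelope.} Let $|j-j_0|\le L$. By \eqref{ct}, $\|\e^{c|\cdot-j|/\ell}G^\circ\chi_j\|\le C\ell^{1/2}$. Near a point $x$ with $|x-j_0|\le|j_0|_a/2$, the finite-range operator $H_0-H^\circ$ has norm at most $C(|\bar\omega|\gamma_0+\ell^{-1})\scal{x-j_0}/|j_0|_a$. Elsewhere it is bounded. Hence
\begin{equation}\label{freeze}
 \|S^{-1/2}(H_0-H^\circ)G^\circ\chi_j\|\le C(|\bar\omega|\gamma_0\ell+1)L/|j_0|_a\le C|j_0|_a^{-c},
\end{equation}
by \eqref{range}. The resolvent identity and \eqref{ct} give the same bound for $S^{1/2}(G-G^\circ)\chi_j$. This proves \eqref{far}. Taking $j=j_0=i$ and transposing, we also get $\|\chi_iGS^{1/2}\|\le C$ for every $i$. So \eqref{freeze} bounds $\chi_i(G-G^\circ)\chi_j$ as well, and \eqref{local0} follows.
\end{proof}

From now on we fix
\[
 \kappa:=\tfrac1{10}\min\{\kappa_0,\alpha/(2d)\},\qquad\eps:=\kappa/100,\qquad N:=10d.
\]
Let $r\ge a/2$. Splitting at $|i-j|=r^{\alpha/d}$, and using \eqref{local0}, its transpose and \eqref{rows}, we obtain at $k=0$, for every $j$,
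\begin{equation}\label{fourth0}
 \sum_{i:\ \max\{|i|_a,|j|_a\}\ge r}S_iT_{ij}^2\le Cr^{-20\kappa}.
\end{equation}

\section{The diffusion form}\label{secforms}

Here we introduce the form that governs the transport of intensity between ports, and we prove that it is coercive in the initial state.

A \emph{field} is a family $X=(X_\nu)$ of Hilbert--Schmidt operators on $\hh$, indexed by the ports. We put
\[
 \scal{X',X}:=\sum_\nu s_\nu\tr X_\nu'^*X_\nu,\qquad\|X\|_{(2)}^2:=\scal{X,X},\qquad\|X\|_{(1)}:=\sum_\nu s_\nu\|X_\nu\|_2 ,
\]
and use the same norms for scalar functions. We always decompose $X_\nu=f_\nu\rho+A_\nu$ with $\tr\rho A_\nu=0$, and we write $f_{\nu\mu}:=f_\nu-f_\mu$.

Consider a state in which \eqref{rows} holds. In the following definitions only its open ports are used. By \eqref{ct}, the block matrix $\bG:=(\sqrt{s_\nu s_\mu}\,G_{\nu\mu})$ has norm at most $C$. Regarding fields as block diagonal matrices, we define
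\begin{gather*}
 \cP(X',X):=\tr X'^*\bG X\bG^*,\qquad \cK(X',X):=\tr X'^*\bG X\bG,\\
 \cD(X',X):=\sum_\nu s_\nu\tr\bigl(A_\nu'^*A_\nu+Z_\nu\im G_{\nu\nu}\bigr),\qquad Z:=\bar f'f\rho+\bar f'A+fA'^* ,
\end{gather*}
and $\cL:=\cD-\cP$. A subscript $k$ indicates the state, and forms are identified with operators through $\scal{\cdot,\cdot}$. The block of $\cD$ at $\nu$ differs from the identity by at most $C\|\im G_{\nu\nu}-\rho\|_2$. This correction is chosen so that $\cL$ annihilates the constant field $\rho$ on both sides. Indeed, with $\pi_{\nu\mu}(M',M):=\tr M'^*G_{\nu\mu}MG_{\nu\mu}^*$, the Ward identity gives
\begin{multline}\label{pair}
 \cL(X',X)=\scal{A',A}+\sum_{\nu,\mu}s_\nu s_\mu\Bigl[\tfrac12\cc_{\nu\mu}\bar f'_{\nu\mu}f_{\nu\mu}+f_{\nu\mu}\pi_{\nu\mu}(A'_\nu,\rho)\\
 -\bar f'_{\nu\mu}\pi_{\nu\mu}(\rho,A_\mu)-\pi_{\nu\mu}(A'_\nu,A_\mu)\Bigr].
\end{multline}
We set $\cE(f):=\cL(f\rho,f\rho)=\frac12\sum s_\nu s_\mu\cc_{\nu\mu}|f_{\nu\mu}|^2$, and we define $\cE^+(f)$ in the same way with $T$ in place of $\cc$.

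These forms will be measured in a fixed norm. A \emph{cell} is a maximal dyadic cube $\Lambda$ whose side is at most $\ell(\Lambda):=\inf_\Lambda\ell$. Its side is comparable to $\ell(\Lambda)$, and its ports have total weight comparable to $\ell(\Lambda)^{d-1}$. For compactly supported functions $F$ that are constant on cells, let
\[
 \cE_*(F):=\sum_{\Lambda,\Lambda'\text{ adjacent}}\ell(\Lambda)^{d-1}|F(\Lambda)-F(\Lambda')|^2 .
\]
For a field on all ports put
\[
 \en X^2:=\inf\bigl\{\cE_*(F)+\|Y\|_{(2)}^2:\ X=F\rho+Y\bigr\}\le\|X\|_{(2)}^2 .
\]
Let $d_0$ be the distance with length element $|dx|/\ell(x)$.

\begin{lemma}\label{sobolev}
{\rm(a)} $|F(x)|\le C|x|_a^{-\alpha/2}\cE_*(F)^{1/2}$.

{\rm(b)} If $M_{ij}\ge0$ and $\sup_j\sum_iM_{ij}\e^{c\,d_0(i,j)}\le C$, then
\[
 \sum_{i,j}\ell(j)^{-1}M_{ij}|F(i)-F(j)|^2\le C\cE_*(F).
\]
\end{lemma}

\begin{proof}
(a) Let $\partial F(y):=\sup_{|y'-y|\le\ell(y)}|F(y')-F(y)|$. Then $\int(\partial F)^2\ell^{-1}dy\le C\cE_*(F)$ and $(\partial F)^2\le C\ell^{1-d}\cE_*(F)$. Also, $|F(x)|$ is at most $C$ times the integral of $\partial F/\ell$ along any ray from $x$. Average over the rays in the half-space $(y-x)\cdot x\ge0$, where $|y|\ge\max\{|x|,|y-x|\}$. By Cauchy--Schwarz,
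\[
 \frac{|F(x)|^2}{\cE_*(F)}\le C\ell(x)^{1-d}+C\int_{\ell(x)}^\infty\frac{r^{1-d}\,dr}{\max\{|x|_a,r\}^{2\alpha}}\le C|x|_a^{-2\alpha}\log|x|_a .
\]

(b) Join $i$ to $j$ by a chain of at most $C(1+d_0(i,j))$ adjacent cells along a geodesic. This gives
\[
 |F(i)-F(j)|^2\le C\e^{c\,d_0(i,j)}\sum_{\Lambda,\Lambda'\text{ adjacent}}\e^{-c\,d_0(\Lambda,j)/2}|F(\Lambda)-F(\Lambda')|^2 .
\]
The ratio $\ell(j)/\ell(\Lambda)$ and its inverse are bounded by a polynomial in $d_0(\Lambda,j)$. Hence $\sum_j\ell(j)^{-1}\e^{-c\,d_0(\Lambda,j)/2}\le C\ell(\Lambda)^{d-1}$, and (b) follows.
\end{proof}

\begin{lemma}\label{coercive}
For fields of finite norm $\|\cdot\|_{(2)}$,
\begin{equation}\label{coer}
 |\cL_0(X',X)|\le C\en{X'}\en X,\qquad\re\cL_0(X,X)\ge c\en X^2 .
\end{equation}
If $X$ is supported in $|\nu|_a\ge r$, where $r\ge a/2$, then
\begin{equation}\label{KP0}
 \|\cK_0X\|_{(2)}\le Cr^{-10\kappa}\|X\|_{(2)},\qquad|\cP_0(X',X)|\le Cr^{-10\kappa}\en{X'}\|X\|_{(1)} .
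\end{equation}
\end{lemma}

\begin{proof}
By density we may assume that the fields have bounded spatial support.

\emph{Step 1: scalar energies.} If $X=F\rho+Y$, then $\|A\|_{(2)}+\|f-F\|_{(2)}\le C\|Y\|_{(2)}$. By \eqref{rows} and Lemma~\ref{sobolev}(b), $\|A\|_{(2)}^2+\cE_0^+(f)\le C\en X^2$. With \eqref{pair}, this gives the first bound in \eqref{coer}.

Multiplication by $\rho^{1/2}$ on the right turns \eqref{far} into a bound on a sum of squared Hilbert--Schmidt norms. By \eqref{zeta}, therefore, $\cc_{ij}\ge c\ell^{1-d}$ for all but $o(\ell^d)$ of the sites $i$ within distance $C\ell$ of $j$, where $\ell=\ell(j)$. Let $\nu,\mu$ lie in equal or adjacent cells. Averaging the triangle inequality over the ports $\lambda$ at sites that are good for both, we get
\[
 |f_{\nu\mu}|^2\le C\sum_\lambda s_\lambda\bigl(\cc_{\nu\lambda}|f_{\nu\lambda}|^2+\cc_{\mu\lambda}|f_{\mu\lambda}|^2\bigr).
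\]
Taking for $F$ the weighted cell averages of $f$, we conclude that
\begin{equation}\label{scalar}
 \cE_0^+(f)\le C\en{f\rho}^2\le C\cE_0(f).
\end{equation}
It thus suffices to bound $\re\cL_0(X,X)$ from below by $c(\cE_0(f)+\|A\|_{(2)}^2)$.

\emph{Step 2: reduction to rank one.} For ports at different sites let $\theta:=\theta(\nu-\mu)$ and $\zeta_{\nu\mu}:=\scal{\rho e_\theta,G_{\nu\mu}\rho e_\theta}/\Gamma(\theta)^2$. At equal sites let $\zeta_{\nu\mu}:=0$. Then $\zeta_{\nu\mu}=\zeta_{\mu\nu}$, and $\cc'_{\nu\mu}:=|\zeta_{\nu\mu}|^2\Gamma(\theta)^2\le\cc_{\nu\mu}$ by Cauchy--Schwarz. By \eqref{far} and its Hilbert--Schmidt version, each column $(\sqrt{s_\nu}(G_{\nu\mu}-\zeta_{\nu\mu}P_\theta))_\nu$ has operator norm $o(1)$. The same holds for rows, by transposition.

In the last three terms of \eqref{pair} we replace $G_{\nu\mu}$ by $\zeta_{\nu\mu}P_\theta$, one factor at a time. In each trace the error factor is cyclically adjacent to a factor $A$ or $A^*$. By Cauchy--Schwarz the total error is therefore $o(1)\|A\|_{(2)}(\|A\|_{(2)}+\cE_0^+(f)^{1/2})$. With $\beta_\nu:=\tr(P_\theta A_\nu)/\Gamma(\theta)$, the real part of the bracket becomes
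\begin{multline*}
 \tfrac12(\cc_{\nu\mu}-\cc'_{\nu\mu})|f_{\nu\mu}|^2+\tfrac12\cc'_{\nu\mu}\bigl(|f_{\nu\mu}+\beta_\nu-\beta_\mu|^2-|\beta_\nu|^2-|\beta_\mu|^2\bigr)\\
 \ge\tfrac\tau4\cc_{\nu\mu}|f_{\nu\mu}|^2-\tfrac{1+2\tau}2\cc'_{\nu\mu}(|\beta_\nu|^2+|\beta_\mu|^2),
\end{multline*}
for every $\tau\in\,]0,1[$.

Consider the measures $m_\nu:=\sum_\mu s_\mu|\zeta_{\nu\mu}|^2\Gamma(\theta)\delta_\theta$ on the sphere, where $\theta=\theta(\nu-\mu)$. They have bounded mass. By \eqref{ward} and \eqref{local0}, $\int P_\theta\,dm_\nu=\rho+o(1)$. The integral $\int P_\theta\,dm$ determines the Fourier transform of $m$, by analyticity. So $m_\nu$ converges weakly to $d\theta$ as $a\to\infty$, uniformly in $\nu$ and $E$ by compactness. The functions $\theta\mapsto\tr P_\theta M$ with $\|M\|_2\le1$ are equicontinuous. Using \eqref{scalar}, we obtain
\[
 \re\cL_0(X,X)\ge\bigl(\tfrac\tau2-o(1)\bigr)\cE_0(f)+(1-o(1))\|A\|_{(2)}^2-(1+2\tau)\sum_\nu s_\nu\int\frac{|\tr P_\theta A_\nu|^2}{\Gamma(\theta)}\,d\theta .
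\]

\emph{Step 3: the gap.} The integral is the quadratic form of a compact non-negative operator on the Hilbert--Schmidt class, and this operator fixes $\rho$. Its non-zero spectrum is that of the kernel $|\scal{e_\theta,e_{\theta'}}|^2(\Gamma(\theta)\Gamma(\theta'))^{-1/2}$ on the sphere. The kernel is continuous, non-negative and positive near the diagonal, and it fixes $\Gamma^{1/2}$. As the sphere is connected, the Perron--Frobenius theorem shows that $1$ is the top eigenvalue and is simple. So the integral is at most $(1-c)\|A_\nu\|_2^2$. A small $\tau$ gives \eqref{coer}.

\emph{Step 4: proof of \eqref{KP0}.} For $X'=F\rho+Y$ and $|\mu|_a\ge r$ we have $\sum_\nu s_\nu T_{\nu\mu}\|X'_\nu\|_2\le Cr^{-10\kappa}(\|Y\|_{(2)}+\cE_*(F)^{1/2})$, by \eqref{fourth0}, \eqref{rows} and Lemma~\ref{sobolev}(a). This is the bound on $\cP_0$.

For $\cK_0$, split $X$ into pieces supported in balls $|j-j_0|\le L/2$, with $L$ as in Lemma~\ref{initial}, such that the doubled balls have bounded overlap. By \eqref{rows} and the Schur test, the blocks of $\cK_0$ that lead out of the doubled balls contribute $O(\e^{-c\log^2r})$. Inside a doubled ball use $|\tr X'^*\bG^{(1)}X\bG^{(2)}|\le\|\bG^{(1)}X\|_2\|\bG^{(2)}X'^*\|_2$ and \eqref{far} to replace $G_{ij}$ by $\zeta(i-j)P_{\theta(i-j)}$. After averaging over the ports at each site, what remains is a convolution, and \eqref{osc} bounds its symbol.
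\end{proof}

\section{Persistence of the resolvent bounds}\label{secflow}

We now prove Theorem~\ref{lap}. The mechanism is that closing a port acts on $\cL$ and on $1-\cK$ like Gaussian elimination, up to an error that is almost centered.

Let $w$ be the port closed in step $k$, and write $G:=G_k$, $G^+:=G_{k+1}$ and $\mathsf v:=\xi_w+s_wg$. Then
\begin{equation}\label{step}
 G^+=G-GB_w^*\Theta B_wG,\qquad\Theta=\mathsf v(1+G_{ww}\mathsf v)^{-1}=\mathsf v-\mathsf vG^+_{ww}\mathsf v .
\end{equation}
For heavy $w$, let $\Sc_w$ denote the Schur complement that eliminates $X_w$. For light $w$, let it denote the restriction to $X_w=0$. Define
\[
 D_k:=\cL_{k+1}-\Sc_w\cL_k,\qquad D'_k:=(1-\cK_{k+1})-\Sc_w(1-\cK_k).
\]
These are forms on all fields, which ignore $w$ and the ports closed earlier. A field is \emph{heavy} if it vanishes on the light ports. The norm of $D_k$ is taken on heavy fields with respect to $\en\cdot$, and that of $D'_k$ on heavy fields with respect to $\|\cdot\|_{(2)}$.

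\begin{theorem}\label{flow}
With probability $1-o(1)$, the following holds for all $E\in I$.
\begin{enumerate}
\item[(i)] In every state, $\|\chi_i(G_k-G_0)\chi_j\|\le\max\{|i|_a,|j|_a\}^{-2\kappa}$ for all $i,j$.
\item[(ii)] In every state, $\sup_j\sum_iS_iT_{ij}^2\le b^{-6\kappa}$.
\item[(iii)] In every round, the partial sums of the $D_k$ and those of the $D'_k$ have norm at most $b^{-\kappa/2}$.
\item[(iv)] During a round, every $\chi_iG_k\chi_j$ stays within $b^{-9\kappa/4}$ of its value at the start of that round.
\end{enumerate}
\end{theorem}

We first examine one step, assuming (i) in the state $k$. Put $\eta:=b^{-\kappa}$ and $\tau:=|\xi_w|+s_w$, so that $\tau\le C\gamma(w)$. Let $\E_w$ be the expectation over $\xi_w$, given the past and $w$. By \eqref{local0}, the bounds \eqref{rows} hold, and
\[
 T_{ij}\le C\scal{i-j}^{-1}+C\max\{|i|_a,|j|_a\}^{-4\kappa}.
\]
The \emph{mismatch} $\mathsf m_\nu:=G_{\nu\nu}-g$ has norm at most $C|\nu|_a^{-2\kappa}$. Interpolation with the trace norm gives $\|\im G_{\nu\nu}-\rho\|_2\le C|\nu|_a^{-\kappa}$. Moreover $\|\Theta\|\le C\tau$, and expanding \eqref{step} yields
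\begin{equation}\label{mean}
 \E_w\Theta=-s_w\bigl(\mathsf m_w+O(\gamma(w))\bigr),\qquad\|\E_w\Theta M\Theta^\sharp-s_wM\|_2\le Cs_w\gamma(w)\|M\|_2 ,
\end{equation}
where $\Theta^\sharp$ is $\Theta$ or $\Theta^*$.

Put $[X]_w^2:=\sum_{\nu\text{ open}}s_\nu T_{\nu w}\|X_\nu\|_2^2$. By Lemma~\ref{sobolev}(a), $[X]_w\le C\en X$. Call $\nu$ \emph{near} $w$ if $|\nu-w|\le b^{\alpha/d}$, and \emph{far} otherwise. The corresponding parts of the seminorm are $[X]_w^{\rm n}$ and $[X]_w^{\rm f}$. For heavy $w$,
\begin{equation}\label{nearfar}
 \sum_{\nu\text{ open, near}}s_\nu\le Cb^{-\alpha}\le C\eta^4,\qquad T_{\nu w}\le C\eta^4\ \text{ for far }\nu,\qquad[X]_w^{\rm f}\le C\eta\en X .
\end{equation}
The last bound follows from the second one and Lemma~\ref{sobolev}(a), because the open ports with $|\nu|_a<b/2$ have negligible weight.

\begin{lemma}\label{onestep}
Assume {\rm(i)} in the state $k$, and let $D$ be $D_k$ or $D'_k$. Then
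\begin{equation}\label{crude}
 |D(X',X)|\le C\tau[X']_w[X]_w .
\end{equation}
If $w$ is heavy, then also
\begin{gather}
 |\E_wD(X',X)|\le C\eta s_w[X']_w[X]_w,\label{drift}\\
 |D(X',X)|\le C\tau\bigl\{([X']_w^{\rm f}+\eta[X']_w^{\rm n})[X]_w+[X']_w^{\rm n}[X]_w^{\rm n}\bigr\},\label{fine}
\end{gather}
and \eqref{fine} holds with $X,X'$ exchanged on the right. In this case $D_k(X',X)$ does not change if constant multiples of $\rho$ are added to $X$ and $X'$.
\end{lemma}

\begin{proof}
On the open ports $\nu\ne w$, consider the column $\bp:=(\sqrt{s_\nu}G_{\nu w})$ and the row $\bq:=(\sqrt{s_\nu}G_{w\nu})$. There $\bG^+=\bG-\bp\Theta\bq$. If $w$ is heavy, the blocks of $\cL_k$ and $1-\cK_k$ at $w$ are $1+O(\eta)$; call their inverses $\cN$ and $\cN'$. If $w$ is light, let $\cN=\cN':=0$. With $J_\nu:=\im(G^+_{\nu\nu}-G_{\nu\nu})$, the definitions give
\begin{align*}
 D_k(X',X)={}&\sum_\nu s_\nu\tr Z_\nu J_\nu+\tr X'^*\bp\Theta\bq X\bG^*+\tr X'^*\bG X(\bp\Theta\bq)^*\\
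 &+\tr\bigl[\bp^*X'^*\bp\,\bigl(s_w\cN(\bq X\bq^*)-\Theta\bq X\bq^*\Theta^*\bigr)\bigr],\\
 D'_k(X',X)={}&\tr X'^*\bp\Theta\bq X\bG+\tr X'^*\bG X\bp\Theta\bq\\
 &+\tr\bigl[\bq X'^*\bp\,\bigl(s_w\cN'(\bq X\bp)-\Theta\bq X\bp\Theta\bigr)\bigr].
\end{align*}

For the sum over $\nu$, note that $\|Z_\nu\|_2\le C\|X'_\nu\|_2\|X_\nu\|_2$. Put $W_{ij}:=B_i(\im G)B_j^*-s_wG_{iw}\rho G_{jw}^*$. The Ward identity for $G^+$ reads
\[
 J_\nu=-2\re\bigl(G_{\nu w}\Theta W_{w\nu}\bigr)+G_{\nu w}\bigl(\Theta W_{ww}\Theta^*-s_w\rho\bigr)G_{\nu w}^* .
\]
By \eqref{major}, $\|J_\nu\|_2\le C\tau T_{\nu w}$. For heavy $w$, \eqref{mean} gives $\|\E_wJ_\nu\|_2\le C\eta s_wT_{\nu w}$. So this sum obeys all the stated bounds.

The terms linear in $\Theta$ are estimated by $\|\bG\|\le C$ and by the fact that $X\bp$, $X^*\bp$, $\bq X$ and $\bq X^*$ have Hilbert--Schmidt norm at most $C[X]_w$. To get \eqref{fine}, note that $\bG$ restricted to the near rows or to the near columns has norm at most $C\eta$, by \eqref{rows} and \eqref{nearfar}. In the remaining terms, each sandwich such as $\bq X\bq^*$ has Hilbert--Schmidt norm at most $C\sum_\nu s_\nu T_{\nu w}\|X_\nu\|_2$. This is at most $C[X]_w$, and for heavy $w$ at most $C([X]_w^{\rm f}+\eta[X]_w^{\rm n})$. For all these terms, \eqref{drift} follows from \eqref{mean}.

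Finally, $\cL_k$ and $\cL_{k+1}$ annihilate the constant field $\rho$ on both sides, and a Schur complement inherits this property. So $D_k(X',\rho)=D_k(\rho,X)=0$ for fields of bounded spatial support, and then in general by \eqref{crude}.
\end{proof}

The probabilistic input is the following. Let $Y_i$ be operators, indexed by the heavy steps of a round, such that $Y_i$ is known after step $i$. With sums and maxima over the heavy steps $i\le k$ of this round, put
\[
 \Xi_k:=\max\Bigl\{\bigl\|\textstyle\sum\E_iY_i^*Y_i\bigr\|^{1/2},\ \bigl\|\sum\E_iY_iY_i^*\bigr\|^{1/2},\ \max_i\sup\|Y_i\|\Bigr\},
\]
where $\sup$ is the essential supremum over the outcomes of step $i$, given its past.

\begin{lemma}\label{conc}
With probability $1-o(1)$, the following holds for all $E\in I$ and all $k$ such that {\rm(i)} holds at $E$ in the states $0,\dots,k$. If $Y_i$ is $D_i$, or $D'_i$, or $\chi_x(G_{i+1}-G_i)\chi_y$ with $|x|_a,|y|_a\le2b$, then
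\begin{equation}\label{freed}
 \Bigl\|\sum_{i\le k}(Y_i-\E_iY_i)\Bigr\|\le Cb^\eps\,\Xi_k+b^{-N}.
\end{equation}
\end{lemma}

\begin{proof}
We use \cite[Cor.~1.3]{Tr}. Let $M_i$ be $n\times n'$ matrix martingale differences with $\|M_i\|\le h$. Consider the event that, for some $k$, $\|\sum_{i\le k}M_i\|\ge v$ while $\sum_{i\le k}\E_iM_i^*M_i$ and $\sum_{i\le k}\E_iM_iM_i^*$ both have norm at most $h^2$. Its probability is at most $(n+n')\exp(-v^2/(2h^2+2hv/3))$.

The quantity $\Xi_k$ is known before step $k$. We may therefore stop before $2\Xi_k$ exceeds $h$, for each of the $O(b)$ dyadic numbers $h\in[\e^{-b},\e^b]$. It follows that, for matrices of size at most $b^C$ and norm at most $\e^{\sqrt b}$, the bound \eqref{freed} with $\frac12b^{-N}$ in place of $b^{-N}$ fails in the round with probability at most $\exp(-cb^\eps)$.

We reduce to this case. Under (i), the functions $G\chi_j\psi$ and $G^*\chi_j\psi$ with $\|\psi\|\le1$ are locally bounded in $\mathrm H^2$, both before and after the step. Given $N'$, there are thus non-random projections of rank at most $b^C$, one for each site, that reproduce all blocks of $G$ and $G^+$ from either side up to $b^{-N'}$. They reproduce $J_\nu$ up to $Cb^{-N'/2}$ in Hilbert--Schmidt norm, since its trace norm is bounded. Insert these projections in the formulas for $Y_i$. In $D_i$ and $D'_i$ drop the ports with $|\nu|_a>2b$, as \eqref{screen} permits, and set the form equal to zero if the block to be inverted is not within $\frac12$ of the identity. The resulting matrices are always defined, have size at most $b^C$, and have norm at most $\exp(C\log^3b)$. Under (i) they approximate $Y_i$ up to $Cb^{-N'/2}$, for every outcome of the step.

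To compare different energies, view $D_i$ as a form in pairs $(F,Y)$, normed by $\cE_*(F)+\|Y\|_{(2)}^2$, through $X=1_{\rm heavy}(F\rho+Y)$. This space does not depend on $E$. Norms change at most by a constant factor, by Lemma~\ref{sobolev}(a) and because the light ports have bounded total weight. Now apply the matrix bound on an energy grid of spacing $\exp(-b^{\eps/2})$. The failure probabilities, summed over the grid, over $x,y$ and over all rounds, are $o(1)$. Under (i) the matrices are Lipschitz in the energy near $E$, with constant $\exp(C\log^3b)$. For $N'$ large, \eqref{freed} therefore passes from the nearest grid point to $E$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{flow}]
We work on the event of Lemma~\ref{conc} and \eqref{light}, fix $E$, and argue by induction. In the state $0$, (i) is trivial and (ii) follows from \eqref{fourth0}. Assume (i) and (ii) in the states up to $k$, and (iii) and (iv) for the steps before $k$. Estimates derived below for the state $k$ then also hold for each earlier state, at its own scale. Call a round \emph{recent} if its scale is at least $b/4$, and put $\delta:=b^{-\kappa/3}$. By \eqref{step}, \eqref{crude} and \eqref{light}, the light steps of a round contribute negligibly to (iii) and (iv).

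\emph{Step 1: the forms in the state $k$.} In this step all fields are heavy. Let $M:=\sum_{i<k}D_i$ and $M':=\sum_{i<k}D'_i$. By (iii) their norms are $o(1)$. Hence $\hat\cL:=\cL_0+M$ satisfies \eqref{coer}, and $\hat\cK:=\cK_0-M'$ has norm $o(1)$. A form $D_i$ does not involve the ports closed up to step $i$, so adding it commutes with their elimination. By induction, $\cL_k$ and $1-\cK_k$ are thus the Schur complements of $\hat\cL$ and $1-\hat\cK$ with respect to all closed heavy ports.

Explicitly, $\cL_k(X',X)=\hat\cL(X',X-X^{\rm c})$. Here $X^{\rm c}$ is supported on the closed ports and solves $\hat\cL(Y,X^{\rm c})=\hat\cL(Y,X)$ for all $Y$ supported there. By the Lax--Milgram lemma,
\begin{equation}\label{lax}
 \en{X^{\rm c}}\le C\sup_Y|\hat\cL(Y,X)|/\en Y,\qquad\text{so that}\qquad|\cL_k(X',X)|\le C\en{X'}\en X .
\end{equation}

Now let $X,X'$ be supported on open ports, and hence in $|\nu|_a\ge b/2$. For every $Y$,
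\[
 |M(Y,X)|\le\delta\en Y\|X\|_{(2)},\qquad|M'(Y,X)|\le\delta\|Y\|_{(2)}\|X\|_{(2)} .
\]
Indeed, (iii) handles the recent rounds, and the others are negligible by \eqref{crude} and \eqref{screen}. If $Y$ is supported on closed ports, then $\hat\cL(Y,X)=(M-\cP_0)(Y,X)$. By \eqref{KP0} and \eqref{lax}, $\en{X^{\rm c}}\le C(\delta\|X\|_{(2)}+b^{-10\kappa}\|X\|_{(1)})$. We insert this in
\[
 \cP_k(X',X)=(\cD_k-\cD_0+\cP_0-M)(X',X)+\hat\cL(X',X^{\rm c}),
\]
where $\cD_k-\cD_0=O(\eta)$. Similarly, $\cK_k=\hat\cK_{\rm oo}+\hat\cK_{\rm oc}(1-\hat\cK_{\rm cc})^{-1}\hat\cK_{\rm co}$, in blocks of open and closed ports. We obtain, for heavy fields on the open ports,
\begin{align}
 |\cP_k(X',X)|&\le C\|X'\|_{(2)}\bigl(\delta\|X\|_{(2)}+b^{-10\kappa}\|X\|_{(1)}\bigr),\label{Pk}\\
 |\cK_k(X',X)|&\le C\delta\|X'\|_{(2)}\|X\|_{(2)} .\label{Kk}
\end{align}

\emph{Step 2: proof of {\rm(iii)}.} Let step $k$ be heavy, and let $X=F\rho+Y$ be a heavy field with $\cE_*(F)+\|Y\|_{(2)}^2\le1$. By \eqref{lax}, applied to $f\rho$, we have $\cE_k(f)\le C$. Since $\|f-F\|_{(2)}\le C$, also $\cE_k(F)\le C$. In the definition of $T$, split $F(i)-F(j)$ at $i'$ and $j'$. Using \eqref{rows} and Lemma~\ref{sobolev}(b), we get
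\[
 \cE_k^+(F)\le C\cE_k(F)+C\sum_{i,i'}S_i\e^{-m|i-i'|/2}|F(i)-F(i')|^2\le C .
\]
With $X^w:=X-F(w)\rho$, it follows that
\begin{equation}\label{sumw}
 \sum_{w\in\cR_k}s_w[X^w]_w^2\le C,\qquad\sum_{w\in\cR_k}s_w\bigl([X^w]_w^{\rm n}\bigr)^2\le C\eta^4 .
\end{equation}
For the second bound we used the first part of \eqref{nearfar}, with Lemma~\ref{sobolev}(b) for the contribution of $F$.

By Lemma~\ref{onestep} we may replace $X$ by $X^w$ in $D_k$. Doing so in both arguments, \eqref{drift} and \eqref{sumw} give $\|\E_kD_k\|\le C\eta/n_k$. Doing so in the second argument only, \eqref{fine} and \eqref{nearfar} give
\[
 \sup_{\en{X'}\le1}|D_k(X',X)|\le C\tau\bigl(\eta[X^w]_w+[X^w]_w^{\rm n}\bigr).
\]
Since $\E_w\tau^2\le Cs_w$, \eqref{sumw} yields $\|\E_kD_k^*D_k\|\le C\eta^2/n_k$. The same bound holds for $D_kD_k^*$, and $\|D_k\|\le Cb^{-\alpha}$ by \eqref{crude}. By \eqref{freed}, the partial sums in the round have norm at most $Cb^\eps\eta\log b\le b^{-\kappa/2}$. The argument for $D'_k$ is the same, with $F=0$.

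\emph{Step 3: proof of {\rm(ii)}.} For a heavy step $i$, put $V_{xy}(i):=\sum_jT_{xj}S_jT_{jy}$, evaluated in the state $i$. By \eqref{step}, the increment of $\chi_xG\chi_y$ has norm at most $Cb^{-\alpha}$, and the conditional second moment of this norm is at most $CV_{xy}(i)/n_i$. By \eqref{mean},
\begin{equation}\label{Gdrift}
 \E_iG_{i+1}-G_i=\frac1{n_i}\sum_{w\in\cR_i}s_wG_iB_w^*\bigl(\mathsf m_w+O(b^{-\alpha})\bigr)B_wG_i .
\end{equation}

Fix $y$, and take norms of functions of $x$ with respect to the weights $S_x$. The function $T_{\cdot y}$ has $\ell^1$-norm at most $C$ and $\ell^2$-norm at most $b^{-3\kappa}$. Convolution with $\e^{-m|\cdot|/2}$ is bounded in both norms. Moreover, $\sum_j\cc_{xj}S_jf_j=\tr\rho\,(\cP(f\rho))_x$, and light ports contribute negligibly. The definition of $T$ and \eqref{Pk} thus give
\begin{equation}\label{V}
 \|V_{\cdot y}(i)\|_{\ell^2}\le C\delta b^{-3\kappa}.
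\end{equation}
Let $r_x(i):=\|\rho^{1/2}B_x(\E_iG_{i+1}-G_i)B_y^*\rho^{1/2}\|_2$. By \eqref{Gdrift}, $r(i)$ is at most $C\eta^2/n_i$ in $\ell^\infty$, because of \eqref{rows}, and also in $\ell^2$, because $\|\bG\|\le C$. Hence the same bound holds in $\ell^4$.

Now consider the state $k+1$ and a site with $|x|_a\ge b/2$. By \eqref{screen}, only recent rounds affect $G_{xy}$. By \eqref{freed}, or by \eqref{screen} where \eqref{freed} does not apply,
\[
 \cc_{xy}^{1/2}\le v_x+Cb^{2\eps-\alpha},\qquad
 v_x:=\cc_{xy}(0)^{1/2}+Cb^{2\eps}\Bigl(\sum_i\frac{V_{xy}(i)}{n_i}\Bigr)^{1/2}+\sum_ir_x(i),
\]
with sums over the heavy steps of recent rounds. Therefore $\cc_{xy}^2\le16v_x^4+Cb^{4\eps-2\alpha}\cc_{xy}$. The weights decrease in time, and the sites with $|x|_a<b/2$ have negligible weight. From \eqref{fourth0}, \eqref{V} and \eqref{rows} we conclude that
\[
 \sum_xS_x\cc_{xy}^2\le C\bigl(b^{-20\kappa}+b^{9\eps}\delta^2b^{-6\kappa}+b^{\eps-8\kappa}+b^{4\eps-2\alpha}\bigr)=o(1)\,b^{-6\kappa}.
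\]
Since $\sum_xS_xT_{xy}^2\le Cb^{-2\alpha}+C\sup_{y'}\sum_xS_x\cc_{xy'}^2$, this proves (ii) in the state $k+1$, even if a new round begins there.

\emph{Step 4: the mismatch.} By (ii), $V_{xy}\le b^{-6\kappa}$. So the martingale part of the change of any block in a round is at most $b^{2\eps-3\kappa}$. To control \eqref{Gdrift} we need a better bound on $\mathsf m$ than (i) provides. For $l\le k$ we have, on the heavy ports open in the state $l$,
\begin{equation}\label{volterra}
 \mathsf m(l)=\mathsf n(l)+\sum_{i<l\text{ heavy}}\frac1{n_i}\cK_i\bigl(1_{\cR_i}\mathsf m(i)\bigr).
\end{equation}
Here $\mathsf n$ collects $\mathsf m(0)$, the martingale parts, the light steps, and the terms $O(b^{-\alpha})$ in \eqref{Gdrift}. Rounds of scale below $|\nu|_a/2$ are screened, so $\|\mathsf n_\nu\|\le C|\nu|_a^{3\eps-3\kappa}$. The local $\mathrm H^2$ bound gives $\|\mathsf m_\nu\|_d\le C$, and then \eqref{volterra} gives $\|\mathsf n_\nu\|_d\le C\log^4|\nu|_a$. For a fixed large $p$, interpolation therefore shows that $\mathsf n(l)$ has norm at most $1$ with respect to
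\[
 \|X\|_{p,l}:=\Bigl(\sum_{\nu\text{ heavy, open in state }l}s_\nu|\nu|_a^{5\kappa p/2}\|X_\nu\|_p^p\Bigr)^{1/p}.
\]
This norm decreases with $l$.

Consider $\cK_i1_{\cR_i}$ as a map into fields on the heavy open ports, at first without the power of $|\nu|_a$. Its norm is at most $C\delta$ for $p=2$, by \eqref{Kk}, and at most $C$ for $p=\infty$, by \eqref{rows}. By the Riesz--Thorin theorem for Schatten classes it is at most $C\delta^{2/p}$ in general. The power of $|\nu|_a$ only changes the constant, because $|w|_a\ge b/2$ on $\cR_i$ and outputs beyond $2b$ are screened. With $y_l:=\|\mathsf m(l)\|_{p,l}$, and with $\delta_i$ the value of $\delta$ at step $i$, \eqref{volterra} gives
\[
 y_l\le1+C\sum_{i<l\text{ heavy}}\frac{\delta_i^{2/p}}{n_i}\,y_i .
\]
The sum of all the coefficients is at most $C\sum_tb_t^{-2\kappa/(3p)}\log b_t=o(1)$. Hence $y_l\le2$ for $l\le k$.

By H\"older's inequality and \eqref{rows}, every block of \eqref{Gdrift} is now at most $Cb^{-5\kappa/2}/n_i$. Together with the bound on the martingale part, this proves (iv). To get (i) in the state $k+1$, put $r:=\max\{|i|_a,|j|_a\}$. Sum (iv) over the rounds of scale at least $r/2$, and use \eqref{screen} for the others. The total is at most $Cr^{-9\kappa/4}\log^2r\le r^{-2\kappa}$.
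\end{proof}

\begin{proof}[Proof of Theorem~\ref{lap}]
Let $I=[E_1,E_2]$, and consider a rectangle $I+\ii[0,y_0]$ with $y_0$ small. Since $\gamma$ vanishes at infinity, $\|H_k(z)-H^a\|\to0$ uniformly on it. Moreover $\|G_k(z)-(H^a-z)^{-1}\|\le\|H_k(z)-H^a\|/(\im z)^2$. The functions $(z-E_1)^2(z-E_2)^2\chi_iG_k(z)\chi_j$ are analytic in the rectangle and continuous on its closure. They converge uniformly on the three upper sides by what was just said, and on $I$ by Theorem~\ref{flow}(iv). By the maximum principle they converge uniformly on the rectangle. This gives the continuous extension. The last assertion follows from Theorem~\ref{flow}(i) and \eqref{local0}.
\end{proof}

\section{Absence of singular continuous spectrum}\label{secspec}

It remains to restore the potential $U_\omega:=H_\omega-H^a$ near the origin. For this we show that an outgoing solution without flux decays rapidly. In this section $a$ is fixed and constants may depend on it.

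Let $\Phi$ be the non-random set of all functions $U_{\omega'}\psi$ of the following kind. The sequence $\omega'$ is bounded by $\|\omega_0\|_\infty$, and for some $E'\in I$ the function $\psi$ solves $H_{\omega'}\psi=E'\psi$ in the ball $|x|<2a$ and has $\mathrm L^2$-norm at most $1$ there.

\begin{lemma}\label{decay}
Almost surely on the event of Theorem~\ref{flow}, there is $C_\omega<\infty$ with the following property. Let $E$ be in the interior of $I$, let $\phi\in\Phi$, and put $\psi:=(H^a-E-\ii0)^{-1}\phi$. If $\im\scal{\phi,\psi}=0$, then $\|\chi_y\psi\|\le C_\omega\scal y^{-2d}$ for all $y$.
\end{lemma}

\begin{proof}
We first check that, for every $\beta>0$ and $h\in\,]0,1[$, the set $\Phi$ has an $h$-net with at most $\exp(C_\beta h^{-\beta})$ elements. Take smooth cutoffs $\varphi_1,\dots,\varphi_{n+1}$ supported in $|x|<2a$, with $\varphi_1=1$ on $|x|\le a$ and $\varphi_{l+1}=1$ on the support of $\varphi_l$. A solution $\psi$ as in the definition of $\Phi$ satisfies
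\[
 \varphi_l\psi=-(H_{\omega'}-E'-\ii)^{-1}\bigl([\Delta,\varphi_l]+\ii\varphi_l\bigr)\,\varphi_{l+1}\psi .
\]
The operator on the right is bounded in the Schatten class of index $d+1$. Thus $U_{\omega'}\psi$ is the image of $\psi$ under an operator whose $j$th singular value is $O(j^{-n/(d+1)})$. This operator is a Lipschitz function of finitely many bounded parameters, and $n$ is arbitrary. The claim follows.

Let $\psi_k^+:=G_k\phi$ and $\psi_k^-:=G_k^*\phi$. Add a $b^{-N'}$-net of $\Phi$ to the union bound in the proof of Lemma~\ref{conc}, and apply the Borel--Cantelli lemma. Almost surely, in all sufficiently late rounds, \eqref{freed} then holds for the increments of $\chi_y\psi_k^\pm$ with $|y|_a\le2b$ and for those of $\scal{\phi,G_k\phi}$, for all $E$ and $\phi$ at once.

Let $v_1(r)$ be the supremum of $\|\chi_y\psi_k^\pm\|$ over both signs, all $k$, and $|y|_a\ge r$. Let $v_2(r)^2$ be the supremum of $\im\scal{\phi,G_k\phi}$ over the states of scale at least $r$. The function $v:=v_1+v_2$ is bounded and decreasing. By \eqref{ward} and \eqref{GK}, $\sum_jS_j\|\chi_j\psi_k^\pm\|^2$ is at most $Cv_2(b)^2$, up to a negligible term.

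The increment of $\chi_y\psi_k^\pm$ is at most $C\tau T_{yw}^{1/2}\|\chi_w\psi_k^\pm\|$. Separate the ports $w\in\cR_k$ near $y$ from those far from $y$, as in \eqref{nearfar}. Up to negligible terms,
\[
 \sum_{w\in\cR_k}s_wT_{yw}\|\chi_w\psi_k^\pm\|^2\le C\eta^4v(b/2)^2 .
\]
The heavy increments are at most $Cb^{-\alpha}v_1(b/2)$, and their conditional means are at most $C\eta^2v_2(b)/n_k$. So a round changes $\chi_y\psi_k^\pm$ by at most $b^{2\eps-2\kappa}v(b/2)+Cb^{-N}$. Rounds of scale below $|y|_a/2$ are screened, and $\psi_0^\pm$ decays faster than any power. For large $r$ it follows that
\begin{equation}\label{v1}
 v_1(r)\le r^{-\kappa}v(r/4)+r^{1-N}.
\end{equation}

The increment of $\scal{\phi,G_k\phi}$ is $-\scal{B_w\psi_k^-,\Theta B_w\psi_k^+}$. In the same way, a round changes this quantity by at most
\[
 b^{2\eps}\bigl(v_1(b/2)v(b/2)+\eta^2v(b)^2\bigr)+Cb^{-N}\le b^{-2\kappa/3}v(b/8)^2+b^{2-N},
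\]
where we used \eqref{v1}. By hypothesis $\im\scal{\phi,G_k\phi}\to0$. Summing over all later rounds, we get $v_2(r)^2\le r^{-\kappa/2}v(r/8)^2+r^{3-N}$. Altogether,
\[
 v(r)\le2r^{-\kappa/4}v(r/8)+2r^{(3-N)/2}
\]
for $r\ge r_\omega$, where $r_\omega$ does not depend on $E$ or $\phi$. Iteration gives $v(r)\le C_\omega r^{(3-N)/2}$, which suffices since $N=10d$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Cover $]0,\infty[\,\setminus\mathcal T$ by the interiors of countably many intervals $I$. The probabilities above tend to $1$ as $a\to\infty$. So, almost surely, for each $I$ there is an $a$ for which the conclusions of Theorem~\ref{lap} and Lemma~\ref{decay} hold. Let $E$ range over the interior of $I$. Let $\chi$ be the indicator function of a ball that contains $|x|\le2a$, and put $R(z):=\chi(H^a-z)^{-1}\chi$, which is compact. Then
\begin{equation}\label{BS}
 \chi(H_\omega-z)^{-1}\chi=R(z)\bigl(1+U_\omega R(z)\bigr)^{-1}.
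\end{equation}

Suppose that $\phi=-U_\omega R(E+\ii0)\phi$ with $\phi\ne0$. Then $\psi:=(H^a-E-\ii0)^{-1}\phi$ solves $H_\omega\psi=E\psi$, and $\phi=-U_\omega\psi$. Normalize $\psi$ in the ball $|x|<2a$. Then $\phi\in\Phi$, and $\scal{\phi,\psi}$ is real. By Lemma~\ref{decay}, $\psi$ is an eigenfunction. Conversely, every eigenfunction with eigenvalue $E$ arises in this way, because $E$ is not an eigenvalue of $H^a$.

By Lemma~\ref{decay} and elliptic regularity, the eigenfunctions so normalized form a precompact subset of $\mathrm L^2(\R^d)$, and their norms are at least $1$. They therefore contain no infinite orthogonal family. Thus the interior of $I$ contains finitely many eigenvalues, counted with multiplicity. At all its other points $1+U_\omega R(E+\ii0)$ is invertible, and \eqref{BS} gives part~(3). The spectrum is purely absolutely continuous near these points. The negative spectrum is discrete, since the potential vanishes at infinity, and the remaining energies form a countable set. This proves part~(2).

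Finally, if $E$ is not an eigenvalue, the imaginary part of \eqref{BS} at $E+\ii0$ equals $(1+R^*U_\omega)^{-1}(\im R)(1+U_\omega R)^{-1}$. It has the same rank as $\im R$. By Theorem~\ref{lap}, and since $\rho$ has infinite rank, this rank exceeds any given number once the ball is large enough. So the absolutely continuous spectrum has infinite multiplicity at almost every $E>0$, which proves part~(1).
\end{proof}

\begin{thebibliography}{FGKM}

\bibitem[Ag]{Ag} S.~Agmon, Spectral properties of Schr\"odinger operators and scattering theory, \emph{Ann. Scuola Norm. Sup. Pisa} (4) \textbf{2} (1975), 151--218.

\bibitem[BY]{BY} S.~Becker and M.~Yang, Lenses make many points: pure point spectrum disproves Simon's $L^2$ conjecture, arXiv:2610.31637.

\bibitem[BDH]{BDH} A.~Black, R.~Drogin and F.~Hern\'andez, Self-consistent equations and quantum diffusion for the Anderson model, arXiv:2506.06468.

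\bibitem[Bo1]{Bo1} J.~Bourgain, On random Schr\"odinger operators on $\Z^2$, \emph{Discrete Contin. Dyn. Syst.} \textbf{8} (2002), 1--15.

\bibitem[Bo2]{Bo2} J.~Bourgain, Random lattice Schr\"odinger operators with decaying potential: some higher dimensional phenomena, in \emph{Geometric Aspects of Functional Analysis}, Lecture Notes in Math. \textbf{1807}, Springer, 2003, 70--98.

\bibitem[De]{De} S.~A.~Denisov, Absolutely continuous spectrum of multidimensional Schr\"odinger operator, \emph{Int. Math. Res. Not.} (2004), no.~74, 3963--3982.

\bibitem[ESY]{ESY} L.~Erd\H os, M.~Salmhofer and H.-T.~Yau, Quantum diffusion of the random Schr\"odinger evolution in the scaling limit, \emph{Acta Math.} \textbf{200} (2008), 211--277.

\bibitem[FGKM]{FGKM} A.~Figotin, F.~Germinet, A.~Klein and P.~M\"uller, Persistence of Anderson localization in Schr\"odinger operators with decaying random potentials, \emph{Ark. Mat.} \textbf{45} (2007), 15--30; arXiv:math-ph/0604020.

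\bibitem[KLS]{KLS} A.~Kiselev, Y.~Last and B.~Simon, Modified Pr\"ufer and EFGP transforms and the spectral analysis of one-dimensional Schr\"odinger operators, \emph{Comm. Math. Phys.} \textbf{194} (1998), 1--45.

\bibitem[KU]{KU} S.~Kotani and N.~Ushiroya, One-dimensional Schr\"odinger operators with random decaying potentials, \emph{Comm. Math. Phys.} \textbf{115} (1988), 247--266.

\bibitem[KS]{KS} R.~Kyng and S.~Sachdeva, Approximate Gaussian elimination for Laplacians: fast, sparse, and simple, arXiv:1605.02353.

\bibitem[OA1]{OA1} OpenAI, Absolutely continuous spectrum for weak-disorder Anderson models in dimensions at least three, preprint (2026), github.com/openai/math.

\bibitem[OA2]{OA2} OpenAI, Pure-point spectrum for the two-dimensional Anderson model at every positive disorder, preprint (2026), github.com/openai/math.

\bibitem[vSW]{vSW} P.~von Soosten and S.~Warzel, Random characteristics for Wigner matrices, \emph{Electron. Commun. Probab.} \textbf{24} (2019).

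\bibitem[Tr]{Tr} J.~A.~Tropp, Freedman's inequality for matrix martingales, \emph{Electron. Commun. Probab.} \textbf{16} (2011), 262--270.

\bibitem[YaYi]{YaYi} F.~Yang and J.~Yin, Delocalization and bulk universality for finite-volume Anderson models at weak disorder, arXiv:2612.36895.

\bibitem[YY]{YY} H.-T.~Yau and J.~Yin, Delocalization of one-dimensional random band matrices, arXiv:2501.01718.

\end{thebibliography}

\end{document}
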